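\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\SOS}{\mathsf{SoS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sq}{\mathrm{sf}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Lifting Sum-of-Squares Lower Bounds:\\ Degree-$2$ to Polynomial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

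\begin{document}
\maketitle

\begin{abstract}
Mohanty, Raghavendra and Xu showed that a degree-$2$ Sum-of-Squares (SoS) solution on the hypercube can be lifted to degree $4$, at a small loss, if its spectral norm is bounded and its off-diagonal entries are at most $\mu\ll1$. We show that the same two conditions give a lift to degree $\Omega(\mu^{-1/2})$, in any number of variables. If the entrywise square of the solution is also well conditioned, there is no loss at all. Lossless lifts can fail at degree $O(1/\mu)$, so the degree is optimal up to a square.

As applications, SoS of degree $\Omega(d^{1/4})$ does not asymptotically improve on the spectral bound for MaxCut in random $d$-regular graphs. The same holds at degree $\Omega((n/\log n)^{1/4})$ for the Sherrington--Kirkpatrick model, and at degree $\Omega(n^{1/4})$ for every symmetric conference matrix.

The lift writes a function on the cube as a multilinear polynomial in $X^{-1}x$, where $X$ is the given solution, and takes a Gaussian expectation. We prove positivity by a recursion on cumulants, without graphical matrices.
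\end{abstract}

\section{Introduction}

The Sum-of-Squares (SoS) hierarchy \cite{Par00,Las01} is a sequence of semidefinite relaxations, indexed by a degree, that contains many of the best known algorithms for optimization over $\{\pm1\}^n$. A lower bound against it is therefore a standard form of evidence that a certification problem is hard. At degree $2$, such a bound is usually a short spectral computation. At higher degrees, the usual route is pseudocalibration \cite{BHK19}, followed by an analysis of the moment matrix that is specific to the input distribution.

Mohanty, Raghavendra and Xu \cite{MRX20} found a way to reuse the degree-$2$ computation. They gave a deterministic condition under which a degree-$2$ solution can be turned into a degree-$4$ solution of nearly the same value. The condition asks only for small entries and moderate norms, so it covers both dense and sparse random instances. This paper shows that a condition of the same kind suffices for polynomially large degree.

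\subsection{Our Results}

\begin{definition}
Let $D$ be even. A \emph{degree-$D$ pseudoexpectation} is a linear functional $\pE$ on the functions $\{\pm1\}^n\to\R$ of degree at most $D$, such that $\pE 1=1$ and $\pE p^2\ge0$ whenever $\deg p\le D/2$. Write $\SOS_2=\{X\in\R^{n\times n}: X\succeq0,\ X_{aa}=1\text{ for all }a\}$. We say that $X\in\SOS_2$ \emph{lifts to degree $D$} if $\pE[xx^\top]=X$ for some degree-$D$ pseudoexpectation.
\end{definition}

The degree-$D$ SoS value of a matrix $A$ is the maximum of $\langle A,X\rangle$ over the matrices $X$ that lift to degree $D$. We write $\circ$ for the entrywise product.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $D\ge4$ be even, and let $X\in\SOS_2$ satisfy
\[
\max_{a\ne b}|X_{ab}|\le\mu,\qquad \|X\|\le L,\qquad X\circ X\succeq\kappa^{-1}\Id .
\]
If $C D^2\kappa^2L^7\mu\le1$, then $X$ lifts to degree $D$.
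\end{theorem}

The number of variables does not appear, and $X$ may be singular. A small amount of noise removes the hypothesis on $X\circ X$.

\begin{theorem}\label{thm:noisy}
Let $X\in\SOS_2$ satisfy $\max_{a\ne b}|X_{ab}|\le\mu$ and $\|X\|\le L$. Let $D\ge 4$ be even and let $0<\eps\le1$. If $CD^2L^7\mu\le\eps^2$, then $(1-\eps)X+\eps\Id$ lifts to degree $D$. In particular, every matrix $A$ has degree-$D$ SoS value at least $(1-\eps)\langle A,X\rangle+\eps\tr A$.
\end{theorem}

For bounded $L$ and constant $\eps$, this raises the degree in \cite{MRX20} from $4$ to $\Omega(\mu^{-1/2})$. The following examples, proved in Appendix~\ref{app:limits}, limit further improvement.

\begin{proposition}\label{prop:limits}
\begin{enumerate}
\item[(a)] For arbitrarily small $\mu$, there is an $X$ satisfying the three bounds of Theorem~\ref{thm:main} with $L,\kappa\le2$ that does not lift to degree $2/\mu+2$.
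\item[(b)] For arbitrarily small $\mu$, there is an $X\in\SOS_2$ with off-diagonal entries at most $\mu$ in magnitude and $\|X\|\le3$ that does not lift to degree $4$.
\end{enumerate}
\end{proposition}

By (b), a lossless lift needs some hypothesis beyond $\mu$ and $L$. By (a), for bounded $L$ and $\kappa$, the best possible degree in Theorem~\ref{thm:main} lies between $\Omega(\mu^{-1/2})$ and $O(\mu^{-1})$. We conjecture that it is $\Theta(\mu^{-1})$, but we do not prove this.

\paragraph{Sherrington--Kirkpatrick model.}
Let $G\sim\mathsf{GOE}(n)$, normalized so that off-diagonal entries have variance $1$. The maximum of $x^\top Gx$ over the cube is about $1.526\,n^{3/2}$ \cite{Tal06}, while the top eigenvalue certifies only $(2+o(1))n^{3/2}$.

\begin{theorem}\label{thm:sk}
For every $\eps>0$ there is $c>0$ such that, with probability $1-o_n(1)$, the degree-$D$ SoS value of $G$ is at least $(2-\eps)n^{3/2}$ for all even $D\le c\,(n/\log n)^{1/4}$.
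\end{theorem}

\paragraph{MaxCut in random $d$-regular graphs.}
For large $d$, the maximum cut contains about a $\frac12+\frac{0.763}{\sqrt d}$ fraction of the edges \cite{DMS17}. The spectral bound is $\frac12+\frac{\sqrt{d-1}}d+o_n(1)$ \cite{Fri08}.

\begin{theorem}\label{thm:maxcut}
For every $\eps>0$ there is $c>0$ such that the following holds for each fixed $d\ge3$. With probability $1-o_n(1)$, for all even $D\le c\,d^{1/4}$, the degree-$D$ SoS relaxation of MaxCut on a random $d$-regular graph has value at least
\[
\frac12+(1-\eps)\frac{\sqrt{d-1}}{d}.
\]
\end{theorem}

We know of no earlier bound of this kind beyond degree $4$.

\paragraph{Explicit instances.}
Theorem~\ref{thm:main} also applies where there is no randomness to calibrate against.

\begin{corollary}\label{cor:etf}
There is an absolute constant $c>0$ such that the Gram matrix of any equiangular tight frame of $n$ unit vectors in $\R^r$ lifts to every even degree $D\le c\,r^{1/4}(r/n)^{7/2}$. Every symmetric conference matrix of order $n$, such as a Paley matrix, has degree-$D$ SoS value exactly $n\sqrt{n-1}$ for all even $2\le D\le c\,n^{1/4}$.
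\end{corollary}

\subsection{Related Work}

The lift of \cite{MRX20} reaches degree $4$ with loss $O(\mu L^4)$, or less if the rows of $X$ are short. At degree $4$ it retains some advantages. Its entries depend only locally on $X$, its dependence on $L$ is milder, and its loss is smaller than that of Theorem~\ref{thm:noisy} when $X\circ X$ is ill conditioned.

The closest work at higher degree is by Kunisky \cite{Kun20}. He lifts $X$ to degree $2k$ provided that $\lambda_{\min}(X)\ge(12k)^{32}\|X\|^5\epsilon^{1/k}$. Here $\epsilon$ is a sum of incoherence quantities, including $\mu$, $\|X\circ X-\Id\|$ and certain sums over trees. This confines the degree to $o(\log(1/\mu))$. It also excludes matrices whose off-diagonal rows have norm $\Omega(1)$, which is the situation in our applications. For low-rank random projections he reaches degree $6$ by a further adjustment. We take from his paper the use of \emph{multiharmonic polynomials} and of the decomposition in Lemma~\ref{lem:rep}. His pseudomoments are explicit sums over forests. Ours are defined implicitly, and exactly, by that decomposition.

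For the Sherrington--Kirkpatrick model, degree-$4$ bounds are due to \cite{MRX20,KB19}. Ghosh, Jeronimo, Jones, Potechin and Rajendran \cite{GJJPR20} reached degree $n^{\delta}$, for an unspecified $\delta>0$, by pseudocalibration. Theorem~\ref{thm:sk} gives every $\delta<1/4$. Their work also covers random subspaces of dimension $n^{2/3+\eps}$, which our dependence on $L$ does not reach. Low-degree calculations suggest that the right degree is nearly linear \cite{BKW20}.

Bandeira and Kunisky \cite{BK18} determined which equiangular tight frames lift to degree $4$. The example in Proposition~\ref{prop:limits}(a) is the parity example of Grigoriev \cite{Gri01} and Laurent \cite{Lau03}. The degree-$2$ solutions that we lift come from \cite{CGHV15,MS16,MRX20}.

\subsection{Technical overview}

\paragraph{The construction.}
A Gaussian $x\sim N(0,X)$ has the right covariance but is not Boolean. To take the Gaussian expectation of a function on the cube, we must first extend the function to $\R^n$. The usual multilinear extension gives a functional that need not be positive. We use instead the extension that is multilinear in $u=X^{-1}x$. These are the multiharmonic polynomials. The resulting functional $\pE$ is Boolean and has covariance $X$ by construction. We show that $\pE p^2$ is within a factor $2$ of the Gaussian expectation of $p^2$ for every multiharmonic $p$ of degree at most $D/2$.

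\paragraph{Cumulants.}
Let $W$ be the cumulant generating function of $u$ under $\pE$, with its quadratic part removed. The construction forces $W$ to have no square-free monomials. The constraints $x_t^2=1$ become a quadratic differential equation for $W$, and we bound $W$ from these two facts alone.

The large terms of $W$ have many repeated variables. Such terms contribute nothing to $\pE p^2$, because $p^2$ has degree at most two in each $u_a$. We therefore use a norm that discounts each repetition by a small factor $\theta$. We apply it to directional derivatives of $W$, which removes all dependence on $n$.

\paragraph{Where the exponent comes from.}
Solving the equation in a fixed degree produces error terms of two kinds. Those that remove a repetition have relative size $\theta D$, and those that create one have relative size $\mu D/\theta$. Both can be made small when $\mu D^2\ll1$. The individual estimates are in the spirit of the factorization method of \cite{MRX20}. Each combines an entry bound, a row norm and a spectral norm.

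\section{Lifts of a degree-$2$ pseudoexpectation}\label{sec:lift}

Fix $X$ as in Theorem~\ref{thm:main}. Since $X$ has unit diagonal, $L,\kappa\ge1$. Until the last proof of this section, and throughout Section~\ref{sec:norms}, we assume $X\succ0$.

Let $\delta>0$ be a small absolute constant, and take $C=\delta^{-3}$. Set
\[
\gamma^2=\frac{\delta}{L^3D},\qquad \theta=\frac{\delta\gamma^2}{\kappa L^{3/2}} .
\]
The hypothesis of Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:par}
\frac{\kappa L^{3/2}\theta}{\gamma^2}=\delta,\qquad \kappa L^{3/2}\theta D\le\delta,\qquad \frac{\kappa L^2\mu D}{\theta}\le\delta .
\end{equation}
In particular $\mu D\le\theta\le\gamma^2\le1$. The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants that do not depend on $\delta$.

Put $u=X^{-1}x$ and $\partial_a=\partial/\partial u_a$. Let $\mathcal H$ be the space of polynomials that are multilinear in $u$. We write $\E$ for the expectation over $x\sim N(0,X)$. Under $\E$, the vector $g=X^{1/2}u$ is a standard Gaussian.

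\begin{lemma}\label{lem:rep}
Every function $f$ on $\{\pm1\}^n$ agrees on the cube with a unique $h_f\in\mathcal H$. Moreover, $\deg h_f\le\deg f$.
\end{lemma}
\begin{proof}
Give polynomials the Fischer inner product, in which the monomials $g^\alpha$ are orthogonal with squared norm $\alpha!$. Multiplication by $g_i$ is adjoint to $\partial/\partial g_i$. Hence multiplication by $x_a=(X^{1/2}g)_a$ is adjoint to $\partial_a$.

Since $\mathcal H=\bigcap_a\ker\partial_a^2$, a homogeneous polynomial of degree $m$ can be written as $h+\sum_ax_a^2r_a$, with $h\in\mathcal H$ of degree $m$ and $r_a$ of degree $m-2$. On the cube it equals $h+\sum_ar_a$. Induction on $m$ gives existence and the degree bound. Uniqueness follows from $\dim\mathcal H=2^n$.
\end{proof}

\begin{definition}[The lift]
For a function $f$ on the cube, let $\pE f=\E h_f$.
\end{definition}

Clearly $\pE1=1$, and $\pE$ vanishes on odd functions. By the proof above, a polynomial $f$ of degree at most $2$ differs from $h_f$ by a linear combination of the polynomials $x_a^2-1$. These have Gaussian mean zero, so $\pE[xx^\top]=X$. It remains to prove positivity.

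We use power series in new variables $\xi_1,\dots,\xi_n$. Write
\[
d_a=\partial/\partial\xi_a,\qquad d_w=\sum_aw_ad_a,\qquad \nabla_t=\sum_aX_{ta}d_a,\qquad f[\alpha]=(d^\alpha f)(0).
\]
Let $f_m$ be the homogeneous part of $f$ of degree $m$. Inside multi-indices we identify sets and elements with their indicator vectors. Thus $I+2a$ is the exponent of $\xi_a^2\prod_{b\in I}\xi_b$. Define
\[
F(\xi)=\pE\exp\big(\langle\xi,u\rangle-\tfrac12\xi^\top X^{-1}\xi\big),\qquad W=\log F .
\]
Both series are even and have no quadratic part, so $W=W_4+W_6+\cdots$.

\begin{lemma}\label{lem:F}
\begin{enumerate}
\item[(a)] $F[I]=W[I]=0$ for every nonempty set $I$.
\item[(b)] For every $t\in[n]$,
\[
(\nabla_t^2+2\xi_t\nabla_t+\xi_t^2)F=0\qquad\text{and}\qquad \nabla_t^2W=-(\xi_t+\nabla_tW)^2 .
\]
\item[(c)] For every polynomial $f$, we have $\pE f=\sum_\alpha \frac{F[\alpha]}{\alpha!}\,\E\,\partial^\alpha f$.
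\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Psi=\exp(\langle\xi,u\rangle-\frac12\xi^\top X^{-1}\xi)$, so that $\E\Psi=1$.

(a) The coefficient $\Psi[I]$ is multilinear in $u$. Hence $F[I]=\E\Psi[I]=0$. So $F-1$ lies in the ideal generated by the $\xi_a^2$, and then so does $\log F$.

(b) We have $(\nabla_t+\xi_t)\Psi=x_t\Psi$, and therefore $(\nabla_t+\xi_t)^2F=F$. Expanding with $\nabla_t\xi_t=1+\xi_t\nabla_t$ gives the first identity. Substituting $F=e^W$ gives the second.

(c) For $f=e^{\langle\xi,u\rangle}$, both sides equal $F(\xi)\exp(\frac12\xi^\top X^{-1}\xi)$. Compare coefficients in $\xi$.
\end{proof}

The following estimate is proved in Section~\ref{sec:norms}.

\begin{lemma}\label{lem:key}
There is an absolute constant $C_1$ such that, for every nonempty $U\subseteq[n]$ and every $j\ge0$ with $m:=2|U|+j\le D$,
\[
\Big(\sum_{|I|=j,\ I\cap U=\emptyset}F[I+2U]^2\Big)^{1/2}\le\big(C_1L\gamma\sqrt m\big)^m .
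\]
\end{lemma}

\begin{theorem}\label{thm:psd}
If $p\in\mathcal H$ has degree at most $D/2$, then $|\pE p^2-\E p^2|\le\frac12\E p^2$.
\end{theorem}
\begin{proof}
Write $\|f\|^2=\E f^2$, and normalize $\|p\|=1$. If $\deg f\le D$, the Hermite expansion gives
\[
\sum_a\|\partial_af\|^2\le L\sum_i\|\partial f/\partial g_i\|^2\le LD\|f\|^2 .
\]
Let $\partial_A=\prod_{a\in A}\partial_a$. Iterating the last bound, and summing over disjoint sets $U$ and $A$, we get
\begin{equation}\label{eq:bern}
\sum_{|U|=s,\ |A|=i}\|\partial_{U\cup A}\,p\|^2\le\frac{(LD)^{s+i}}{s!\,i!}.
\end{equation}

Apply Lemma~\ref{lem:F}(c) and the Leibniz rule. Since $p$ is multilinear in $u$,
\[
\pE p^2=\sum_{U,A,B}F[A+B+2U]\;\E\big[\partial_{U\cup A}\,p\cdot\partial_{U\cup B}\,p\big],
\]
where $U,A,B$ range over pairwise disjoint sets. By Lemma~\ref{lem:F}(a), the terms with $U=\emptyset$ sum to $\E p^2$.

Now fix $|U|=s\ge1$, $|A|=i$ and $|B|=i'$. Only $m:=2s+i+i'\le D$ contributes. Each set arises as $A\cup B$ in at most $2^m$ ways. Apply Cauchy--Schwarz over $(A,B)$ using Lemma~\ref{lem:key}, and then over $U$ using \eqref{eq:bern}. These terms contribute at most
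\[
2^{m/2}\big(C_1L\gamma\sqrt m\big)^m\frac{(LD)^{m/2}}{\sqrt{s!\,s!\,i!\,i'!}}\le\big(O(\gamma L^{3/2}\sqrt D)\big)^m=\big(O(\sqrt\delta)\big)^m .
\]
Here we used $m^m\le e^mm!\le(4e)^m\,s!\,s!\,i!\,i'!$. There are at most $m^2$ triples $(s,i,i')$ for each $m\ge2$. So the total is at most $\frac12$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:noisy}]
If $X\succ0$ and $\deg f\le D/2$, then $\pE f^2=\pE h_f^2\ge0$ by Lemma~\ref{lem:rep} and Theorem~\ref{thm:psd}. So $X$ lifts to degree $D$.

For general $X$, put $X_\eps=(1-\eps)X+\eps\Id\succ0$. This matrix obeys the same bounds $\mu$ and $L$, and
\[
X_\eps\circ X_\eps=(1-\eps)^2\,X\circ X+(2\eps-\eps^2)\Id .
\]
The right side is at least $\eps\Id$, which proves Theorem~\ref{thm:noisy}. Under the hypothesis of Theorem~\ref{thm:main} it is also at least $\kappa^{-1}\Id$, so $X_\eps$ lifts for every $0<\eps\le1$. The degree-$D$ pseudoexpectations form a compact set, since their moments lie in $[-1,1]$. Letting $\eps\to0$ shows that $X$ lifts.
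\end{proof}

\section{Norm Bounds}\label{sec:norms}

This section proves Lemma~\ref{lem:key}. We first bound the derivatives of $W$ by induction on the degree, and then pass from $W$ to $F$.

Let $Y=X-\Id$ and $K=(X\circ X)^{-1}$. Let $\one_a$ be the $a$-th coordinate vector, and let $\row(P)$ be the largest Euclidean norm of a row of $P$. We have $\row(Y)\le\row(X)\le\sqrt L$, $\|Y\|\le L$ and $\|K-\Id\|\le\kappa$. Since $\Id-K=K(Y\circ Y)$, we also have
\begin{equation}\label{eq:K}
\|(K-\Id)\one_a\|\le\kappa\mu\sqrt L\qquad\text{for all }a .
\end{equation}

\subsection{Weighted norms}

The \emph{excess} of a multi-index is $\ex(\alpha)=\sum_a\max(\alpha_a-1,0)$. Put $\nu(\alpha)=\theta^{2\ex(\alpha)}/\alpha!$, and define
\[
\|f\|_\theta^2=\sum_\alpha\nu(\alpha)f[\alpha]^2,\qquad
\|f\|_{\theta,t}^2=\sum_\alpha\frac{\theta^{2\ex(\alpha+t)}}{\alpha!}f[\alpha]^2,\qquad
\|f\|_\sq^2=\sum_{I\subseteq[n]}f[I]^2 .
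\]
The last of these measures the square-free part of $f$. Both $\|f\|_{\theta,t}$ and $\|f\|_\sq$ are at most $\|f\|_\theta$.

\begin{fact}\label{fact:basic}
Let $P,Q$ be matrices with rows indexed by $t\in[n]$, and let $s\in\R^n$. Let $f,f_t$ be homogeneous of degree $i$, and let $h,h_t$ be homogeneous of degree $j$.
\begin{enumerate}
\item[(a)] $\|P^\top\diag(s)Q\|_F\le\row(P)\|Q\|\|s\|$. Dually, for every $Z$, the diagonal of $PZQ^\top$ has Euclidean norm at most $\row(P)\|Q\|\|Z\|_F$.
\item[(b)] $\|fh\|\le\binom{i+j}{i}^{1/2}\|f\|\|h\|$ holds both for $\|\cdot\|_{\theta,t}$ and for $\|\cdot\|_\sq$.
\item[(c)] $\big\|\sum_ts_tf_th_t\big\|_\sq\le\binom{i+j}{i}^{1/2}\|s\|\cdot\max_t\|f_t\|_\sq\cdot\max_{\|w\|=1}\big\|\sum_tw_th_t\big\|_\sq$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (a) follows from $\|\diag(s)P\|_F\le\row(P)\|s\|$. For (b), the Leibniz rule and Cauchy--Schwarz give
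\[
\frac{(fh)[\alpha]^2}{\alpha!}\le\binom{i+j}{i}\sum_{\beta+\beta'=\alpha}\frac{f[\beta]^2}{\beta!}\cdot\frac{h[\beta']^2}{\beta'!},
\]
and the function $\alpha\mapsto\ex(\alpha+t)$ is superadditive. For (c), the same use of Cauchy--Schwarz bounds the left side by $\binom{i+j}{i}^{1/2}\|P^\top\diag(s)Q\|_F$, where $P_{tI}=f_t[I]$ and $Q_{tJ}=h_t[J]$. Now apply (a).
\end{proof}

For odd $m$, define
\[
\rho_m=\max_{\|w\|=1}\|d_wW_{m+1}\|_\theta,\qquad \sigma_m=\max_a\|d_aW_{m+1}\|_\theta,\qquad N_m=\max(\rho_m,\sqrt m\,\sigma_m),
\]
and let
\[
B_m=\theta\gamma^{m-1}\sqrt{m!}\,/m^2 .
\]

\begin{lemma}\label{lem:W}
$N_m\le B_m$ for every odd $m$ with $3\le m<D$.
\end{lemma}

The next three subsections prove this lemma.

\subsection{Monomials with a repeated variable}

\begin{lemma}\label{lem:repeat}
If $V$ is homogeneous of degree $m$, with $2\le m\le D$, then
\[
\|V\|_\theta\lesssim\|V\|_\sq+\kappa\theta\Big(\sum_t\|\nabla_t^2V\|_{\theta,t}^2\Big)^{1/2}.
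\]
\end{lemma}
\begin{proof}
Fix a multi-index $\beta$ of degree $m-2$, with support $S$. Let $\lambda_a=\theta$ for $a\in S$ and $\lambda_a=1$ otherwise, and put $\Lambda=\diag(\lambda)$. Then $\theta^{\ex(\beta+a)}=\theta^{\ex(\beta)}\lambda_a$ and $\theta^{\ex(\beta+2a)}=\theta^{\ex(\beta)+1}\lambda_a$. Define vectors $q,r,h$, all depending on $\beta$, by
\[
q_a=V[\beta+2a],\qquad r_t=(\nabla_t^2V)[\beta],\qquad h_t=\sum_{b\ne c}X_{tb}X_{tc}V[\beta+b+c].
\]

\paragraph{Reduction to $q$.}
If $\alpha$ is not square-free, split its term in $\|V\|_\theta^2$ among the indices $a$ in proportion to $\alpha_a(\alpha_a-1)$. For $\alpha=\beta+2a$ we have $\alpha_a(\alpha_a-1)/\alpha!=1/\beta!$ and $\sum_b\alpha_b(\alpha_b-1)\ge\ex(\beta)+1$. Hence
\begin{equation}\label{eq:split}
\|V\|_\theta^2\le\|V\|_\sq^2+\theta^2\sum_\beta\frac{\nu(\beta)}{\ex(\beta)+1}\|\Lambda q\|^2 .
\end{equation}
Expanding $\nabla_t^2$ gives $r=(X\circ X)q+h$, so $q=K(r-h)$. Let $\Pi_S$ be the coordinate projection onto $S$. By \eqref{eq:K} and \eqref{eq:par},
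\[
\|\Lambda K\Lambda^{-1}\|\le1+\|K-\Id\|+\theta^{-1}\|(K-\Id)\Pi_S\|_F\le1+\kappa+\kappa\mu\sqrt{Lm}/\theta\lesssim\kappa .
\]
Therefore $\|\Lambda q\|\lesssim\kappa(\|\Lambda r\|+\|\Lambda h\|)$. Note that $\sum_\beta\nu(\beta)\|\Lambda r\|^2=\sum_t\|\nabla_t^2V\|_{\theta,t}^2$.

\paragraph{Bounding $\Lambda h$.}
Let $Z_{bc}=\lambda_b\lambda_cV[\beta+b+c]$ for $b\ne c$, and $Z_{bb}=0$. Put $Z_S=\Pi_SZ\Pi_S$.

First consider the terms of $h$ in which one of the two indices lies outside $S$. By symmetry we may call that index $c$. Apply Fact~\ref{fact:basic}(a) with $P=\Lambda X\Lambda^{-1}$ and $Q=X$. Since $\row(P)^2\le L+m\mu^2/\theta^2\lesssim L$, these terms contribute $O(L^{3/2})\|Z\|_F$ to $\|\Lambda h\|$.

For distinct $b,c\in S$, write $X_{tb}X_{tc}=Y_{tb}X_{tc}+\Id_{tb}Y_{tc}$. Apply the same fact with $P=Y\Pi_S$, for which $\row(P)\le\mu\sqrt m$, and with $Q=X$ or $Q=\Id$. Altogether,
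\[
\|\Lambda h\|\lesssim L^{3/2}\|Z\|_F+L\mu\sqrt m\,\theta^{-2}\|Z_S\|_F .
\]

\paragraph{Summing over $\beta$.}
For $\alpha=\beta+b+c$ with $b\ne c$, we have $\nu(\beta)Z_{bc}^2=\alpha_b\alpha_c\,\nu(\alpha)V[\alpha]^2$. Hence
\[
\sum_\beta\nu(\beta)\|Z\|_F^2\le m^2\|V\|_\theta^2 .
\]
If $b,c\in S$, then $\alpha_b,\alpha_c\ge2$ and $\ex(\beta)+1=\ex(\alpha)-1\ge\ex(\alpha)/2$. The entries of $\alpha$ that are at least $2$ sum to at most $2\ex(\alpha)$. Hence
\[
\sum_\beta\frac{\nu(\beta)}{\ex(\beta)+1}\|Z_S\|_F^2\le8m\|V\|_\theta^2 .
\]
Substituting in \eqref{eq:split} gives
\[
\|V\|_\theta\lesssim\|V\|_\sq+\kappa\theta\Big(\sum_t\|\nabla_t^2V\|_{\theta,t}^2\Big)^{1/2}+\Big(\kappa L^{3/2}\theta m+\frac{\kappa L\mu m}{\theta}\Big)\|V\|_\theta .
\]
By \eqref{eq:par} the last coefficient is at most $2\delta$, so that term can be absorbed into the left side.
\end{proof}

\subsection{Monomials with exactly one square}

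Fix an odd $m$ with $3\le m<D$, and assume $N_j\le B_j$ for all odd $j$ with $3\le j<m$. Let $G_{t,1}=\xi_t$, and let $G_{t,j}=\nabla_tW_{j+1}$ for odd $j\ge3$. Lemma~\ref{lem:F}(b) says that
\begin{equation}\label{eq:rec}
\nabla_t^2W_{m+1}=-\sum_{i+j=m-1}G_{t,i}\,G_{t,j},
\end{equation}
where $i$ and $j$ range over positive odd integers. We will use the bound $\sum_{i+j=m-1}(ij)^{-2}\lesssim m^{-2}$. Define
\[
\pi_m=\max_a\Big(\sum_{|I|=m-1,\ a\notin I}W[I+2a]^2\Big)^{1/2}.
\]

\begin{lemma}\label{lem:square}
$\sqrt m\,\pi_m\lesssim\delta(B_m+N_m)$.
\end{lemma}
\begin{proof}
Fix $a$. In this proof $I$ ranges over the sets of size $m-1$ that avoid $a$. Put
\[
s=K\one_a,\qquad s'=s-\one_a,\qquad \Theta=X\diag(s)X,\qquad \Theta'=X\diag(s')X .
\]
By \eqref{eq:K} and Fact~\ref{fact:basic}(a), we have $\|s'\|\le\kappa\mu\sqrt L\le\theta$ and $\|\Theta'\|_F\le\kappa\mu L^2$. Also $\Theta_{bc}=X_{ab}X_{ac}+\Theta'_{bc}$, and the diagonal of $\Theta$ is $(X\circ X)s=\one_a$.

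Multiply \eqref{eq:rec} by $s_t$ and sum over $t$. This gives
\[
-W[I+2a]=T_0(I)+\sum_{b\ne c}\Theta_{bc}W[I+b+c],\qquad T_0(I)=\sum_{i+j=m-1}\sum_ts_t(G_{t,i}G_{t,j})[I].
\]
By Lemma~\ref{lem:F}(a), a pair $b\ne c$ contributes only if $b\in I$ or $c\in I$. Since $\Theta_{bb}=0$ for $b\in I$, we obtain $-W[I+2a]=T_0(I)+2T_1(I)-T_2(I)$, where
\[
T_1(I)=\sum_{b\in I}(d_{\Theta\one_b}W)[I+b],\qquad T_2(I)=\sum_{b,c\in I}\Theta_{bc}\,(d_bW)[I+c].
\]
We bound each $T_k$ in the $\ell_2$ norm over $I$.

\paragraph{Bounding $T_0$.}
For odd $j$ with $3\le j<m$, the induction hypothesis gives $\|G_{t,j}\|_\sq\le\sqrt LB_j$ and $\|\sum_tw_tG_{t,j}\|_\sq\le LB_j\|w\|$. Also $\|s\|\le2$. By Fact~\ref{fact:basic}(c), a term with $i,j\ge3$ has norm
\[
O(L^{3/2})\binom{m-1}{i}^{1/2}B_iB_j .
\]
Suppose instead that $i=1$ and $j\ge3$. The summand $t=a$ vanishes, because $a\notin I$, so we may replace $s$ by $s'$. Since $\|s'\|\le\theta=B_1$ and $\|\sum_tw_t\xi_t\|_\sq=\|w\|$, the same bound holds. The case $j=1$ is symmetric, and the term $i=j=1$ has no square-free part. Therefore
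\[
\|T_0\|\lesssim L^{3/2}\theta^2\gamma^{m-3}\sqrt{(m-1)!}\,/m^2\le\delta B_m/\sqrt m .
\]

\paragraph{Bounding $T_1$.}
The multi-indices $I+b$ with $b\in I$ are distinct, and each has weight $\nu=\theta^2/2$. So for every vector $w$,
\begin{equation}\label{eq:one}
\sum_I\sum_{b\in I}(d_wW)[I+b]^2\le2\theta^{-2}\|d_wW_{m+1}\|_\theta^2 .
\end{equation}
For $b\in I$ we have $\Theta\one_b=Y_{ab}\,X\one_a+\Theta'\one_b$. Apply Cauchy--Schwarz over $b\in I$. Then use \eqref{eq:one} with $w=X\one_a$ for the first part, and with each $w=\Theta'\one_b$ for the second. We get
\[
\|T_1\|\lesssim\sqrt m\,\big(\mu\sqrt L+\|\Theta'\|_F\big)\rho_m/\theta\lesssim\sqrt m\,\kappa\mu L^2\rho_m/\theta .
\]

\paragraph{Bounding $T_2$.}
We have $\sum_{b\ne a}\max_{c\ne a}\Theta_{bc}^2\le2\mu^2L+2\|\Theta'\|_F^2$. Apply Cauchy--Schwarz over the at most $m^2$ pairs $(b,c)$, and then \eqref{eq:one} with each $w=\one_b$. We get
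\[
\|T_2\|\lesssim m\,\kappa\mu L^2\sigma_m/\theta .
\]

By \eqref{eq:par}, it follows that $\sqrt m\,(\|T_1\|+\|T_2\|)\lesssim(\kappa\mu L^2m/\theta)N_m\le\delta N_m$.
\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Lemma~\ref{lem:W}]
Keep $m$ and the induction hypothesis as above. Let $w$ be a unit vector and $V=d_wW_{m+1}$. Put $\omega_i=i^{-1/2}$ if $w$ is a coordinate vector, and $\omega_i=1$ otherwise. We bound the two terms in Lemma~\ref{lem:repeat}.

By Lemma~\ref{lem:F}(a), every set $J$ of size $m$ satisfies $V[J]=\sum_{a\in J}w_aW[J+a]$. Cauchy--Schwarz gives $\|V\|_\sq\le\sqrt m\,\pi_m$, and for a coordinate vector we have $\|V\|_\sq\le\pi_m$ directly. In both cases, Lemma~\ref{lem:square} gives
\begin{equation}\label{eq:sfpart}
\|V\|_\sq\lesssim\delta\,\omega_m(B_m+N_m).
\end{equation}

Next, \eqref{eq:rec} gives $\nabla_t^2V=-2\sum_{i+j=m-1}(d_wG_{t,i})\,G_{t,j}$. For odd $i,j<m$, we claim that
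\begin{equation}\label{eq:G}
\|G_{t,j}\|_{\theta,t}\le\sqrt LB_j,\qquad \Big(\sum_t\|d_wG_{t,i}\|_{\theta,t}^2\Big)^{1/2}\le\frac{L\sqrt i}{\theta}\,\omega_iB_i .
\end{equation}
For $j=1$ and $i=1$, the left sides are $\theta$ and $1$ respectively, and $B_1=\theta$. For $j\ge3$, the first bound follows from $\row(X)\le\sqrt L$. For $i\ge3$, let $f=d_wW_{i+1}$, so that $\|f\|_\theta\le\omega_iB_i$. Since $\nu(\beta)\le\theta^{-2}(\beta_b+1)\nu(\beta+b)$,
\[
\sum_t\|\nabla_tf\|_\theta^2\le L^2\sum_\beta\sum_b\nu(\beta)f[\beta+b]^2\le L^2\theta^{-2}\,i\,\|f\|_\theta^2 .
\]
This proves \eqref{eq:G}. Combining it with Fact~\ref{fact:basic}(b) and $i\omega_i\le m\omega_m$, we get
\begin{align*}
\kappa\theta\Big(\sum_t\|\nabla_t^2V\|_{\theta,t}^2\Big)^{1/2}
&\lesssim\kappa L^{3/2}\sum_{i+j=m-1}\sqrt i\,\omega_i\binom{m-2}{j}^{1/2}B_iB_j\\
&=\kappa L^{3/2}\theta^2\gamma^{m-3}\sqrt{(m-2)!}\sum_{i+j=m-1}\frac{i\,\omega_i}{(ij)^2}\ \lesssim\ \delta\,\omega_mB_m .
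\end{align*}
With \eqref{eq:sfpart} and Lemma~\ref{lem:repeat}, this gives $\|V\|_\theta\lesssim\delta\,\omega_m(B_m+N_m)$. Maximizing over $w$ yields $N_m\lesssim\delta(B_m+N_m)$. Since $N_m$ is finite and $\delta$ is small, $N_m\le B_m$.
\end{proof}

\subsection{From cumulants to moments}

Let $R=1/(26\gamma)$. For a polynomial $f$ in $\xi$, define
\[
\tn f=\sum_j\frac{R^j}{\sqrt{j!}}\,\|f_j\|_\sq .
\]
By Fact~\ref{fact:basic}(b), this seminorm is submultiplicative. Call $z\in\R^n$ \emph{flat} if $\|z\|_2\le R$ and $\|z\|_\infty\le\theta R/\sqrt D$.

\begin{lemma}\label{lem:flat}
If $z$ is flat and $m\le D$, then $\tn{F_m(z+\xi)}\le3$.
\end{lemma}
\begin{proof}
Let $V$ be homogeneous of degree $k$, with $1\le k\le D$. For $|I|=j$, the coefficient of $\prod_{a\in I}\xi_a$ in $V(z+\xi)$ is $\sum_{|\beta|=k-j}V[\beta+I]z^\beta/\beta!$. By Cauchy--Schwarz, its square is at most
\[
\Big(\sum_{|\beta|=k-j}\frac{\theta^{2\ex(\beta+I)}}{\beta!}V[\beta+I]^2\Big)\Big(\sum_{|\beta|=k-j}\frac{\theta^{-2\ex(\beta+I)}}{\beta!}z^{2\beta}\Big).
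\]
Summed over $I$, the first factor is at most $\binom kj\|V\|_\theta^2$. For the second, put $\tau=k/R^2$, so that $\tau z_a^2/\theta^2\le1$ for all $a$. The second factor is at most
\[
\tau^{-(k-j)}\prod_{a\in I}e^{\tau z_a^2/\theta^2}\prod_{a\notin I}\Big(1+\theta^2\big(e^{\tau z_a^2/\theta^2}-1\big)\Big)\le\tau^{-(k-j)}e^{j+2\tau\|z\|_2^2}\le(R^2/k)^{k-j}e^{3k}.
\]
Since $k^{k-j}j!\ge k!$, summing over $j$ gives
\[
\tn{V(z+\xi)}\le(k+1)\,2^{k/2}e^{3k/2}R^k\|V\|_\theta/\sqrt{k!}\le(13R)^k\|V\|_\theta/\sqrt{k!}\,.
\]

Now let $k$ be odd with $3\le k<D$, and write
\[
W_{k+1}(z+\xi)=W_{k+1}(\xi)+\int_0^1(d_zW_{k+1})(sz+\xi)\,ds .
\]
The first term has seminorm zero by Lemma~\ref{lem:F}(a), and each $sz$ is flat. Lemma~\ref{lem:W} therefore gives
\[
\tn{W_{k+1}(z+\xi)}\le R\,(13R)^kB_k/\sqrt{k!}\le(R\theta/\gamma)(13R\gamma)^k\le2^{-k}.
\]
These bounds sum to at most $1$. Since $F_m$ is the degree-$m$ part of $\exp(W_4+\dots+W_D)$, submultiplicativity gives $\tn{F_m(z+\xi)}\le e$.
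\end{proof}

Write $y_a=\sum_bY_{ab}d_b$, so that $\nabla_a=d_a+y_a$.

\begin{lemma}\label{lem:dirs}
Let $r\le m\le D$, and let $a_1,\dots,a_r$ be a list in which no index occurs more than twice. Then $\|y_{a_1}\cdots y_{a_r}F_m\|_\sq\le3\,(2L\sqrt m/R)^m$, where $0^0=1$.
\end{lemma}
\begin{proof}
For $r=0$, this follows from Lemma~\ref{lem:F}(a). Otherwise, take uniformly random signs $\eps_1,\dots,\eps_r$ and let
\[
z=\frac{R}{2L\sqrt r}\sum_i\eps_i\,Y\one_{a_i}.
\]
Since $\|\sum_i\eps_i\one_{a_i}\|_2^2\le2r$, we have $\|z\|_2\le R$. Also $\|z\|_\infty\le R\mu\sqrt r\le\theta R/\sqrt D$. So $z$ is flat. By polarization,
\[
y_{a_1}\cdots y_{a_r}F_m=\Big(\frac{2L\sqrt r}{R}\Big)^r\,\E_{\eps}\Big[\eps_1\cdots\eps_r\,\frac{d_z^rF_m}{r!}\Big].
\]
The polynomial $d_z^rF_m/r!$ is the part of $F_m(z+\xi)$ of degree $m-r$ in $\xi$. By Lemma~\ref{lem:flat}, its square-free norm is at most $3\sqrt{(m-r)!}\,R^{-(m-r)}\le3(\sqrt m/R)^{m-r}$.
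\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Fix $U$ and $j$, and put $\psi=2L\sqrt m/R=52L\gamma\sqrt m$. Let $I$ range over the sets of size $j$ that are disjoint from $U$. Consider operators
\[
\mathcal D=\prod_{a\in U}\mathcal D_a,\qquad \mathcal D_a\in\{d_a^2,\ d_ay_a,\ y_a^2,\ d_a,\ y_a,\ 1\}.
\]
Suppose $\mathcal D$ has order $\ell$, and $\mathcal D_a=d_a^2$ for exactly $k$ indices $a$. We show by induction on $k$ that
\begin{equation}\label{eq:pins}
\Big(\sum_I(\mathcal DF)[I]^2\Big)^{1/2}\le3\cdot8^k\,\psi^{\ell+j}.
\end{equation}
The case $\mathcal D=\prod_{a\in U}d_a^2$ gives the lemma.

If $k=0$, then $(\mathcal DF)[I]=(y_{a_1}\cdots y_{a_r}F_{\ell+j})[I\cup U']$ for a fixed subset $U'\subseteq U$. Since $\ell+j\le m$, Lemma~\ref{lem:dirs} applies.

If $k>0$, write $\mathcal D=\mathcal D'd_a^2$, where $\mathcal D_a=d_a^2$. By Lemma~\ref{lem:F}(b),
\[
-d_a^2F=(2d_ay_a+y_a^2)F+2\xi_a(d_a+y_a)F+\xi_a^2F .
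\]
Apply $\mathcal D'$ and take the coefficient at $I$. Since $a\notin I$, each factor $\xi_a$ must be differentiated. The factors $d_b$ of $\mathcal D'$ have $b\ne a$ and commute with $\xi_a$. Each of the at most $m$ factors $y_b$ satisfies $[y_b,\xi_a]=Y_{ab}$.

The result is thus a linear combination of operators of the allowed form, with $k-1$ in place of $k$. Their orders are $\ell$, $\ell-2$ and $\ell-4$. The absolute values of their coefficients sum to at most $3$, $4m\mu$ and $(m\mu)^2$ respectively. Since $\mu\le\gamma^2$, we have $m\mu\le\psi^2$. So the bound grows by a factor of at most $3+4+1=8$, which proves \eqref{eq:pins}.
\end{proof}

\section{SoS Lower Bound for the Sherrington--Kirkpatrick Hamiltonian}

As in \cite{MS16,MRX20}, the degree-$2$ solution is a rescaled projection onto the top eigenvectors.

\begin{proof}[Proof of Theorem~\ref{thm:sk}]
Assume $\eps<1$. All statements below hold with probability $1-o_n(1)$. We have $\|G\|\le3\sqrt n$ and $|\tr G|\le n$. By the semicircle law, there is $\eta=\eta(\eps)\in(0,1/2)$ such that the top $r=\lceil\eta n\rceil$ eigenvalues of $G$ are at least $(2-\eps/4)\sqrt n$.

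Let $P$ project onto the corresponding eigenvectors. By orthogonal invariance, $P$ is a uniformly random projection of rank $r$. For a fixed unit vector $w$, the variable $w^\top Pw$ has the law $\mathrm{Beta}(r/2,(n-r)/2)$. It lies within $O(\sqrt{\log n/n})$ of $r/n$, except with probability $n^{-3}$. Apply this to the vectors $\one_a$ and $(\one_a+\one_b)/\sqrt2$. It follows that $X_0=(n/r)P$ differs from $\Id$ by $O_\eps(\sqrt{\log n/n})$ in every entry.

Let $S$ be the diagonal matrix with $S_{aa}=(X_0)_{aa}^{-1/2}$, and put $X=SX_0S\in\SOS_2$. Then $\|S-\Id\|=o(1)$, and $X$ obeys the bounds $L=2/\eta$ and $\mu=O_\eps(\sqrt{\log n/n})$. Moreover,
\[
\langle G,X\rangle\ge\langle G,X_0\rangle-\|SGS-G\|\tr X_0\ge(2-\eps/4-o(1))\,n^{3/2}.
\]
Theorem~\ref{thm:noisy}, with noise $\eps/4$, applies for $D\le c(\eps)(n/\log n)^{1/4}$. It gives value at least $(2-\eps)n^{3/2}$.
\end{proof}

\section{SoS Lower Bound for MaxCut in random $d$-regular graphs}

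We quote the degree-$2$ solution of \cite[Section 5]{MRX20}, which adapts the construction of \cite{CGHV15,MS16}.

\begin{theorem}[\cite{MRX20}]\label{thm:seed}
For every $\eps>0$ there is $\Gamma=\Gamma(\eps)$ such that the following holds for each fixed $d\ge3$. Let $A$ be the adjacency matrix of a random $d$-regular graph on $n$ vertices. With probability $1-o_n(1)$, some $X\in\SOS_2$ satisfies
\[
\langle-A,X\rangle\ge(1-\eps)\,2\sqrt{d-1}\,n,\qquad \|X\|\le\Gamma,\qquad \max_{a\ne b}|X_{ab}|\le\Gamma/\sqrt d .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:maxcut}]
Assume $\eps<1$, and take $X$ from Theorem~\ref{thm:seed} with parameter $\eps/2$. Theorem~\ref{thm:noisy}, with noise $\eps/2$, applies whenever $CD^2\Gamma^8d^{-1/2}\le\eps^2/4$. This holds for $D\le c(\eps)d^{1/4}$. Since $\tr A=0$, the resulting pseudoexpectation satisfies
\[
\pE[-x^\top Ax]\ge(1-\eps)\,2\sqrt{d-1}\,n .
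\]
The fraction of edges cut by $x$ is $\frac12-\frac{x^\top Ax}{2dn}$, and the theorem follows.
\end{proof}

\section{SoS Lower Bounds for explicit instances}

\begin{proof}[Proof of Corollary~\ref{cor:etf}]
We may assume $r\ge2$. The Gram matrix $X$ of an equiangular tight frame has norm $n/r$. Its off-diagonal entries have a common magnitude $\mu$, with $\mu^2=\frac{n-r}{r(n-1)}\le\frac1r$. Hence
\[
X\circ X=(1-\mu^2)\Id+\mu^2\one\one^\top\succeq\tfrac12\Id,
\]
and Theorem~\ref{thm:main} applies with $\kappa=2$.

A symmetric conference matrix $A$ has zero diagonal and $\pm1$ entries elsewhere, and $A^2=(n-1)\Id$. So $X=\Id+A/\sqrt{n-1}$ is such a Gram matrix, with $r=n/2$. It satisfies $\langle A,X\rangle=n\sqrt{n-1}=n\|A\|$, which matches the spectral upper bound. Decreasing $c$ if necessary gives the second claim.
\end{proof}

\begin{thebibliography}{GJJPR20}
\small
\bibitem[BHK+19]{BHK19} B.~Barak, S.~Hopkins, J.~Kelner, P.~Kothari, A.~Moitra and A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.}, 2019.
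\bibitem[BK18]{BK18} A.~Bandeira and D.~Kunisky. A Gramian description of the degree 4 generalized elliptope. arXiv:1812.11583.
\bibitem[BKW20]{BKW20} A.~Bandeira, D.~Kunisky and A.~Wein. Computational hardness of certifying bounds on constrained PCA problems. \emph{ITCS}, 2020.
\bibitem[CGHV15]{CGHV15} E.~Cs\'oka, B.~Gerencs\'er, V.~Harangi and B.~Vir\'ag. Invariant Gaussian processes and independent sets on regular graphs of large girth. \emph{Random Structures Algorithms}, 2015.
\bibitem[DMS17]{DMS17} A.~Dembo, A.~Montanari and S.~Sen. Extremal cuts of sparse random graphs. \emph{Ann. Probab.}, 2017.
\bibitem[Fri08]{Fri08} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.}, 2008.
\bibitem[GJJPR20]{GJJPR20} M.~Ghosh, F.~G.~Jeronimo, C.~Jones, A.~Potechin and G.~Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine planes. \emph{FOCS}, 2020. arXiv:2009.01874.
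\bibitem[Gri01]{Gri01} D.~Grigoriev. Complexity of Positivstellensatz proofs for the knapsack. \emph{Comput. Complexity}, 2001.
\bibitem[KB19]{KB19} D.~Kunisky and A.~Bandeira. A tight degree 4 sum-of-squares lower bound for the Sherrington--Kirkpatrick Hamiltonian. arXiv:1907.11686.
\bibitem[Kun20]{Kun20} D.~Kunisky. Positivity-preserving extensions of sum-of-squares pseudomoments over the hypercube. arXiv:2009.07269.
\bibitem[Las01]{Las01} J.~B.~Lasserre. Global optimization with polynomials and the problem of moments. \emph{SIAM J. Optim.}, 2001.
\bibitem[Lau03]{Lau03} M.~Laurent. Lower bound for the number of iterations in semidefinite hierarchies for the cut polytope. \emph{Math. Oper. Res.}, 2003.
\bibitem[MRX20]{MRX20} S.~Mohanty, P.~Raghavendra and J.~Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. \emph{STOC}, 2020. arXiv:1911.01411.
\bibitem[MS16]{MS16} A.~Montanari and S.~Sen. Semidefinite programs on sparse random graphs and their application to community detection. \emph{STOC}, 2016.
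\bibitem[Par00]{Par00} P.~Parrilo. \emph{Structured semidefinite programs and semialgebraic geometry methods in robustness and optimization}. PhD thesis, Caltech, 2000.
\bibitem[Tal06]{Tal06} M.~Talagrand. The Parisi formula. \emph{Ann. of Math.}, 2006.
\end{thebibliography}

\appendix
\section{Limits of lifting}\label{app:limits}

\begin{proof}[Proof of Proposition~\ref{prop:limits}]
(a) Let $n\ge3$ be odd and let $X=(n\Id-\one\one^\top)/(n-1)$. Then $\mu=1/(n-1)$, $\|X\|\le3/2$ and $X\circ X\succeq\frac34\Id$. Every function on the cube has degree at most $n$, so a pseudoexpectation of degree $2n=2/\mu+2$ is a true expectation. A lift of $X$ would give $(\sum_ax_a)^2$ mean zero. This is impossible, because $n$ is odd.

(b) Let $r\ge4$ be a power of $2$. Let $h_1,\dots,h_r$ be an orthonormal basis of $\R^r$ with entries $\pm r^{-1/2}$. Put
\[
S=\big(\Id+\tfrac12(\one_1\one_2^\top+\one_2\one_1^\top)\big)^{1/2},\qquad v_b=Sh_b/\|Sh_b\| .
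\]
Let $X$ be the Gram matrix of $\one_1,\dots,\one_r,v_1,\dots,v_r$. The matrix $S$ differs from $\Id$ only in a $2\times2$ block, and $\|Sh_b\|^2=1\pm1/r$. So $X$ has off-diagonal entries $O(r^{-1/2})$, and $\|X\|\le1+\frac43\|S\|^2=3$.

Suppose that $X$ lifts to degree $4$, and call the variables $y_1,\dots,y_r,z_1,\dots,z_r$. The linear form $\ell_b=z_b-\langle v_b,y\rangle$ satisfies $\pE(\ell_by_1)^2=\pE\ell_b^2=0$. By Cauchy--Schwarz,
\[
\pE\big[(1-\langle v_b,y\rangle^2)\,y_1y_2\big]=\pE\big[\ell_by_1\cdot(z_b+\langle v_b,y\rangle)y_2\big]=0 .
\]
Multiply by $\|Sh_b\|^2$ and sum over $b$. We have $\sum_b\|Sh_b\|^2=r$, and $\sum_b\langle Sh_b,y\rangle^2=r+y_1y_2$ on the cube. Hence $\pE(y_1y_2)^2=0$, although $(y_1y_2)^2=1$.
\end{proof}

\end{document}
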